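\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\R^d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\varkappa}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Ups}{\Upsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\negl}{O(t^{-\infty})}

\title{Classification of entire solutions for a class of nonlocal and local Fisher--KPP equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

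\begin{document}
\maketitle

\begin{abstract}
We find all entire solutions with values between the constant states $0$ and $\theta$ for a class of monostable equations on $\X$ with anisotropic nonlocal diffusion and a local or nonlocal reaction. The solutions different from $\theta$ are in an explicit homeomorphic correspondence with the finite measures on the spreading set of the equation. Dirac masses give planar waves, and the boundary of the spreading set accounts for the minimal speeds. Nothing is assumed about the solutions as $t\to-\infty$. The proof also covers the classical Fisher--KPP equation, for which it confirms a conjecture of Hamel and Nadirashvili.

\textbf{Keywords:} entire solution, hair-trigger effect, nonlocal diffusion, Fisher--KPP equation, traveling wave, global attractor

\textbf{2020 Mathematics Subject Classification:} 35B08, 35B40, 35C07, 35K57, 47G20
\end{abstract}

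\section{Introduction}

The subject of this paper is the following equation on $\X$, $d\geq1$:
\begin{equation}\label{eq:basic}
\frac{\partial u}{\partial t}(x,t)=\ka(a*u)(x,t)-mu(x,t)-u(x,t)(Gu)(x,t).
\end{equation}
Here $\ka>m>0$, $a$ is a probability density, the convolution is taken in $x$, and $G$ is a nonnegative, possibly nonlocal, mapping. In population dynamics, $u$ is the density of individuals which reproduce at the rate $\ka$, scatter their offspring according to $a$, and die at the rate $m+Gu$. With $\beta:=\ka-m$ and $Lu:=\ka(a*u-u)$, the equation takes the reaction-diffusion form
\begin{equation}\label{eq:RD}
\frac{\partial u}{\partial t}=Lu+u(\beta-Gu).
\end{equation}
We also allow $L=\Delta$ with a local $G$. Then \eqref{eq:RD} is the equation of Fisher \cite{Fis} and Kolmogorov, Petrovsky and Piskunov \cite{KPP}.

Our equations have two constant solutions, $0$ and $\theta>0$. Finkelshtein and Tkachov \cite{FT} proved the \emph{hair-trigger effect} for \eqref{eq:basic}: every nontrivial solution with values in $[0,\theta]$ tends to $\theta$, locally uniformly in a suitably moving frame. For $L=\Delta$, this is due to Aronson and Weinberger \cite{AW}. The effect identifies the final state but, as noted in \cite{FT}, it gives no full description of the level sets. Our aim is to find all the ways in which the transition from $0$ to $\theta$ can take place. If a solution is observed in a bounded window, placed anywhere in space at a large time, then every limiting picture is an \emph{entire solution}, i.e.\ a solution defined for all $t\in\R$. The task is therefore to classify the entire solutions.

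The simplest ones are planar traveling waves. For their uniqueness in the nonlocal setting, see \cite{CC,CDM,FKT19}. The spreading of solutions to the Cauchy problem was studied in \cite{Wei,FKT21} and, recently, in \cite{GLL}.

For $L=\Delta$ and a concave reaction, Hamel and Nadirashvili \cite{HN99,HN01} constructed an infinite-dimensional family of entire solutions by mixing planar waves. They allowed any finite measure of waves faster than the minimal speed $c_*$, together with finitely many waves of the speed $c_*$. They showed in \cite{HN01} that an entire solution belongs to this family if
\begin{equation}\label{eq:HN}
\max_{|x|\leq c|t|}u(x,t)\to0,\quad t\to-\infty,\qquad\text{for some }c>c_*,
\end{equation}
and conjectured that the family is dense in the set of all entire solutions. The question was taken up for $d=1$ in \cite{HR}. Entire solutions for heterogeneous media and for nonlocal diffusion were constructed in \cite{Zla,LSW,LZ}. The difficulty in removing \eqref{eq:HN} lies at the minimal speed. There, a solution need not be dominated by any entire solution to the linearized equation, and the nonlinearity cannot be neglected even as $t\to-\infty$.

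We obtain a complete classification, in all dimensions, for both types of diffusion. Let $e^{t\gamma(\xi)}$ be the exponential order of the fundamental solution to the linearized equation at the point $t\xi$, so that $\Ups=\{\gamma\geq0\}$ is the spreading set. We prove that, for each entire solution $u\not\equiv\theta$, the measures
\begin{equation}\label{eq:mut}
\mu_u^t(d\xi):=t^{d/2}\,\gamma(\xi)\,e^{t\gamma(\xi)}\,u(-t\xi,-t)\,d\xi,\qquad\xi\in\Ups,
\end{equation}
converge as $t\to\infty$. The limit determines $u$, and every finite measure on the closed set $\Ups$ occurs. In particular, the conjecture of \cite{HN01} is true. To our knowledge, no full classification was available even for $u_t=u_{xx}+u(1-u)$.

The proof starts with a quantitative hair-trigger effect. It shows that, at the time $-t$, the nonlinearity matters only in a layer of width $\log^2t$ around $-t\,\partial\Ups$. In the variables $\xi=-x/t$, $\tau=1/t$, the equation is then close to a linear parabolic equation in $\Ups$ with the Dirichlet condition, and the limit of \eqref{eq:mut} is the initial trace of its solution. We justify this by duality. For $L=\Delta$, the change of variables is the Appell transform, which Widder \cite{Wid} used to represent positive solutions to the heat equation. The idea that the nonlinearity acts as an absorbing boundary comes from the work on Bramson's correction \cite{Bra,HNRR,Gra}. Weighted integrals of the nonlinear term were used in \cite{BBD}.

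Section~\ref{sec:main} contains the assumptions and the results. Section~\ref{sec:linear} collects comparison and linear estimates, and Section~\ref{sec:ht} gives the quantitative hair-trigger effect. The main theorems are proved in Section~\ref{sec:proofs}. Two computations are postponed to the Appendix.

\section{Assumptions and main results}\label{sec:main}

Let $B_r(x)$ be the open ball of radius $r$ centered at $x$, and $B_r:=B_r(0)$. In the \emph{nonlocal case} \eqref{eq:basic}, we suppose that
\begin{gather}
m>0,\qquad\beta=\ka-m>0;\tag{A1}\label{A1}\\
a\in L^\infty(\X),\textit{ and }a\geq\varrho\textit{ a.e.\ on }B_\varrho\textit{ for some }\varrho>0;\tag{A2}\label{A2}\\
\textit{the set }\mathcal{O}:=\Bigl\{\la\in\X:\int_\X a(y)e^{\la\cdot y}dy<\infty\Bigr\}\textit{ is open}.\tag{A3}\label{A3}
\end{gather}
No symmetry of $a$ is required. The mapping $G$ has the form
\begin{equation}\tag{A4}\label{A4}
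\begin{gathered}
Gv=g(b*v),\textit{ where }g:[0,\theta]\to[0,\beta]\textit{ is non-decreasing and }l\textit{-Lipschitz},\\
g(0)=0,\qquad g(\theta)=\beta,\qquad g(s)<\beta\textit{ for }s<\theta.
\end{gathered}
\end{equation}
The reaction is either local or dominated by the dispersal:
\begin{equation}\tag{A5}\label{A5}
b=\delta_0,\textit{ or }b\textit{ is a probability density with }l\theta\,b\leq\ka a.
\end{equation}
In the \emph{classical case}, $L=\Delta$, $\beta>0$, and \eqref{A4} holds with $b=\delta_0$. Throughout the paper, one of these two cases is assumed.

For each Borel function $0\leq\phi\leq\theta$, there is a unique solution $Q_t\phi$ to \eqref{eq:RD} with the initial condition $\phi$ and with values in $[0,\theta]$. Moreover, $\phi\leq\psi$ implies $Q_t\phi\leq Q_t\psi$. In the nonlocal case, this follows from \cite[Section~2]{FT}, since \eqref{A5} makes the mapping $v\mapsto\ka a*v-vGv+(\beta+l\theta)v$ order-preserving.

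\begin{defn}
An \emph{entire solution} is a function $u:\X\times\R\to[0,\theta]$ such that $u(\cdot,t)=Q_{t-s}u(\cdot,s)$ for all $s<t$. We denote by $\E$ the set of entire solutions $u\not\equiv\theta$, with the topology of locally uniform convergence.
\end{defn}

We set $\La(\la):=\ka\int a(y)e^{\la\cdot y}dy-m$ in the nonlocal case, and $\La(\la):=\beta+|\la|^2$ in the classical one. The function $\La$ is smooth on $\mathcal{O}$, has a positive definite Hessian, tends to $\infty$ at $\partial\mathcal{O}$, and satisfies $\La(\la)\geq c|\la|^2-C$. Hence the minimum in
\begin{equation}\label{eq:gamma}
\gamma(\xi):=\min_\la\bigl(\La(\la)-\la\cdot\xi\bigr),\qquad\xi\in\X,
\end{equation}
is attained at a single point $\la_\xi$, which is smooth in $\xi$. With $\La_\xi:=\La(\la_\xi)$, we have
\begin{equation}\label{eq:dual}
\begin{gathered}
\nabla\La(\la_\xi)=\xi,\quad\La_\xi=\gamma(\xi)+\la_\xi\cdot\xi,\quad\nabla\gamma(\xi)=-\la_\xi,\quad\gamma''(\xi)=-\La''(\la_\xi)^{-1},\\
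\gamma(\xi)\leq C-c|\xi|,\qquad|\la_\xi|\leq C(1+|\xi|).
\end{gathered}
\end{equation}
The concave function $\gamma$ attains its maximum $\beta$ at the mean drift $\m:=\nabla\La(0)$. Thus
\[
\Ups:=\{\xi\in\X:\gamma(\xi)\geq0\}
\]
is a convex compact set with a smooth boundary, and $\m$ is in its interior. The functions
\[
e_\xi(x,t):=\exp(\La_\xi t-\la_\xi\cdot x)
\]
solve the linearized equation $\partial_tv=Lv+\beta v$.

Let $\M$ be the set of finite nonnegative Borel measures on $\Ups$, with the weak topology. Let $\M_0$ be its dense subset of measures supported on finitely many interior points of $\Ups$.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item For each $u\in\E$, the measures \eqref{eq:mut} converge weakly to some $\mu_u\in\M$ as $t\to\infty$.
\item The mapping $u\mapsto\mu_u$ is a homeomorphism of $\E$ onto $\M$. Its inverse, denoted by $\mu\mapsto u_\mu$, satisfies $u_\mu\to\theta$ locally uniformly as $\mu(\Ups)\to\infty$.
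\item One has $u_\mu\leq u_\nu$ if and only if $\mu\leq\nu$. For $x_0\in\X$ and $t_0\in\R$,
\begin{equation}\label{eq:shift}
u_\mu(\cdot+x_0,\cdot+t_0)=u_\nu,\qquad\text{where }\nu(d\xi)=e_\xi(x_0,t_0)\,\mu(d\xi).
\end{equation}
\end{enumerate}
\end{thm}

The next theorem gives the consequences for the Cauchy problem and for traveling waves, planar or not.

\begin{thm}\label{thm:cons}
\begin{enumerate}
\item For all $\eps,R>0$, there exists $T$ with the following property. For each initial condition $0\leq\phi\leq\theta$, each $x_0\in\X$ and each $t_0\geq T$, there exists $\mu\in\M_0$ such that
\[
\bigl|(Q_{t_0+t}\phi)(x_0+x)-u_\mu(x,t)\bigr|\leq\eps,\qquad|x|,|t|\leq R.
\]
\item If $\mu$ is a positive multiple of $\delta_\xi$, then $u_\mu$ is a non-decreasing function of $\La_\xi t-\la_\xi\cdot x$ with the limits $0$ and $\theta$.
\item Let $c\in\X$. The solution $u_\mu$ depends on $x-ct$ only if and only if $\mu$ is concentrated on $\{\xi\in\Ups:\La_\xi=\la_\xi\cdot c\}$. In particular, there are no nonconstant waves with a velocity in the interior of $\Ups$. For $c\in\partial\Ups$, the nonconstant wave is planar and unique up to translations.
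\end{enumerate}
\end{thm}

\begin{rem}
By \eqref{eq:gamma}, $e_\xi(s\m,s)\geq e^{\beta s}$ for $s\geq0$. Hence, by Theorem~\ref{thm:main}, for every nonzero $u\in\E$, the function $u(x+t\m,t)$ increases in $t$ from $0$ to $\theta$. Thus the global attractor of \eqref{eq:RD} is the one-point compactification of $\M$, and the hair-trigger effect on it is the exponential growth of the total mass.
\end{rem}

\begin{rem}
We do not treat kernels without exponential moments, or nonlocal reactions for which the comparison principle fails.
\end{rem}

\subsection*{Examples}

\begin{exmp}[\bf The classical Fisher--KPP equation]
Consider $\partial_tu=\Delta u+f(u)$, where $f\in C^2([0,\theta])$ is concave, positive on $(0,\theta)$, and $f(0)=f(\theta)=0$. Then \eqref{A4} holds with $\beta=f'(0)$ and $g(s)=\beta-f(s)/s$. Here $\gamma(\xi)=\beta-|\xi|^2/4$, and $\Ups$ is the closed ball of radius $c_*=2\sqrt\beta$. For $\mu\in\M_0$, the solution $u_\mu$ satisfies \eqref{eq:HN} by \eqref{eq:sandwich} below, so that it belongs to the family of \cite{HN01}. Since $\M_0$ is dense in $\M$, Theorem~\ref{thm:main} proves the conjecture of Hamel and Nadirashvili. It also shows that waves of the minimal speed can be mixed according to any finite measure on the sphere.
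\end{exmp}

\begin{exmp}[\bf Nonlocal diffusion with a local reaction]
The same $f$ is allowed in $\partial_tu=\ka(a*u-u)+f(u)$ if $f'(0)<\ka$. Under \eqref{A2}, the assumption \eqref{A3} holds for all kernels with compact support or Gaussian decay, and for $a(x)=Ce^{-|x|}$.
\end{exmp}

\begin{exmp}[\bf The spatial logistic equation]
Let $Gu=\ka^-a^-*u$, where $\ka^->0$ and $a^-$ is a probability density. Then $\theta=\beta/\ka^-$, and \eqref{A5} reads $\ka a\geq\beta a^-$. This is exactly the condition for the comparison principle given in \cite{FT}.
\end{exmp}

\section{Comparison and linear estimates}\label{sec:linear}

Let $p_t$ be the probability measure such that $e^{tL}v=p_t*v$, and set $P_tv:=e^{\beta t}p_t*v$. We denote by $C$ and $c$ positive constants which may change from line to line.

\begin{lem}\label{lem:kato}
Let $u_1,u_2$ be solutions with values in $[0,\theta]$, and $w:=u_1-u_2$. There exists a function $n$ such that
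\begin{gather}
|u_1Gu_1-u_2Gu_2|\leq n\leq2l\,(u_1+u_2)\;b*(u_1+u_2),\label{eq:nbound}\\
\partial_t|w|\leq L|w|+\beta|w|-n\label{eq:kato}
\end{gather}
in the sense of distributions.
\end{lem}

\begin{proof}
We have $Gu_1-Gu_2=q\,(b*w)$, where $0\leq q(x,t)\leq l$. Therefore,
\begin{equation}\label{eq:w}
\partial_tw=Lw+\beta w-wGu_1-qu_2\,(b*w).
\end{equation}
The function $n:=|w|Gu_1+qu_2\,(b*|w|)$ satisfies \eqref{eq:nbound}. If $b=\delta_0$, then \eqref{eq:kato} is Kato's inequality. Otherwise, the nonlocal part of \eqref{eq:w} has the kernel $\ka a(y)-q(x,t)u_2(x,t)b(y)$, which is nonnegative by \eqref{A5}, and \eqref{eq:kato} follows again.
\end{proof}

Since $0\leq Gv\leq\beta$, Duhamel's formula and \eqref{eq:kato} give
\begin{equation}\label{eq:QP}
p_t*\phi\leq Q_t\phi\leq P_t\phi,\qquad|Q_t\phi-Q_t\psi|\leq P_t|\phi-\psi|.
\end{equation}

\begin{lem}\label{lem:compact}
Any sequence of solutions with values in $[0,\theta]$, defined for $t\geq-T_j$ with $T_j\to\infty$, has a subsequence which converges locally uniformly to an entire solution. Entire solutions are continuous.
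\end{lem}

\begin{proof}
In the classical case, this is parabolic regularity. In the nonlocal case, $\partial_tu$ is bounded. Apply \eqref{eq:w} to $u_1=u(\cdot+h,\cdot)$ and $u_2=u$. Then $|a*w|\leq\theta\|a(\cdot+h)-a\|_{L^1}$, and the same holds for $b$ if it is a density. Hence $\partial_t|w|\leq\delta(h)-m|w|$, where $\delta(h)\to0$ as $h\to0$, and
\[
|u(x+h,t)-u(x,t)|\leq\delta(h)/m+\theta e^{-m(t+T_j)}.
\]
The Arzel\`a--Ascoli argument gives a limit, which is a solution by \eqref{eq:QP}.
\end{proof}

We fix the compact neighborhood $V:=\{\gamma\geq-1\}$ of $\Ups$. For $\xi\in\X$, consider the tilted probability measure
\[
p_t^\xi(dy):=e^{\beta t-\La_\xi t+\la_\xi\cdot y}\,p_t(dy).
\]

\begin{lem}\label{lem:tilt}
The following holds uniformly in $\xi\in V$. The measure $p_t^\xi$ has the mean $t\xi$ and a variance at most $Ct$. For $t\geq1$, it is the sum of a nonnegative measure of mass at most $e^{-ct}$ and a density $f\geq0$ with $\|\nabla f\|_{L^1}\leq Ct^{-1/2}$. For large $t$, one has $f\geq ct^{-d/2}$ on $B_{\sqrt t}(t\xi)$.
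\end{lem}

The proof is given in the Appendix. Next, we introduce the \emph{depth} $D$ and the \emph{weight} $H$:
\[
D(y,t):=t\gamma(y/t),\qquad H(y,t):=t^{-d/2}e^{D(y,t)},\qquad y\in\X,\ t>0.
\]
By \eqref{eq:dual}, $D$ is Lipschitz on the convex cone $\{(y,t):y\in tV\}$.

Set $\check P_rF(y):=e^{\beta r}\int F(y+\zeta)\,p_r(d\zeta)$. For a fixed $t>0$ and for $s\geq t$, $z\in\X$, define the measures $k_{z,s}$ by
\begin{equation}\label{eq:kdef}
k_{z,s}(\psi):=\frac{e^{\beta(s-t)}}{H(z,s)}\int\psi(z-\zeta)H(z-\zeta,t)\,p_{s-t}(d\zeta).
\end{equation}
Then, for bounded $\psi$ and $F$,
\begin{equation}\label{eq:kdual}
\int\psi(y)H(y,t)\,\check P_{s-t}F(y)\,dy=\int F(z)H(z,s)\,k_{z,s}(\psi)\,dz.
\end{equation}

\begin{lem}\label{lem:k}
The mass of $k_{z,s}$ is at most $(s/t)^{d/2}$. If $z\in sV$ and $1\leq t\leq s\leq2t$, then
\begin{equation}\label{eq:kconc}
\int|y-tz/s|\,k_{z,s}(dy)\leq C\sqrt{s-t}.
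\end{equation}
If, in addition, $s-t\geq1$, then $k_{z,s}$ is the sum of a measure of mass at most $Ce^{-c(s-t)}$ and a density $f$ with $\|\nabla f\|_{L^1}\leq C(s-t)^{-1/2}$.
\end{lem}

\begin{proof}
Let $\xi=z/s$. Since $D(z,s)=\La_\xi s-\la_\xi\cdot z$, we can rewrite \eqref{eq:kdef} as
\[
k_{z,s}(\psi)=(s/t)^{d/2}\int(\psi\chi)(z-\zeta)\,p^\xi_{s-t}(d\zeta),\qquad\chi(y):=e^{-tI(y/t)},
\]
where $I(\xi'):=\gamma(\xi)+\nabla\gamma(\xi)\cdot(\xi'-\xi)-\gamma(\xi')\geq0$. Thus $\chi\leq1$. For $\xi\in V$, \eqref{eq:dual} gives
\[
I(\xi')\geq c\min\{|\xi'-\xi|^2,|\xi'-\xi|\},\qquad|\nabla I(\xi')|\leq C|\xi'-\xi|.
\]
Hence $|\nabla\chi|\leq Ct^{-1/2}$, and it remains to apply Lemma~\ref{lem:tilt}.
\end{proof}

The last lemma of this section provides the test functions. For a function $\Phi(\xi,\tau)$, we denote by $\|\Phi\|_k$ the supremum, over the relevant values of $\tau$, of its $C^k$-norm in $\xi$.

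\begin{lem}\label{lem:wkb}
There exists a second-order elliptic operator $\A$ in the variable $\xi$, with smooth coefficients and the principal part $\frac12\operatorname{tr}(\La''(\la_\xi)\nabla^2)$, such that the following holds. Let $\Phi$ be smooth with bounded derivatives, and set
\[
\omega(y,t):=\Phi(y/t,1/t)H(y,t),\qquad\mathcal{R}:=\partial_t\omega-L\omega-\beta\omega.
\]
Then, for $t\geq1$,
\begin{gather}
|\mathcal{R}|\leq\bigl(t^{-2}|\partial_\tau\Phi+\A\Phi|(y/t,1/t)+Ct^{-3}\|\Phi\|_3\bigr)H,\qquad y\in tV,\label{eq:Rin}\\
\int_{\X\setminus tV}|\mathcal{R}|\,dy\leq C\bigl(\|\Phi\|_2+\|\partial_\tau\Phi\|_0\bigr)e^{-t/2}.\label{eq:Rout}
\end{gather}
\end{lem}

This is also proved in the Appendix.

\section{A quantitative hair-trigger effect}\label{sec:ht}

For $\eta\in(0,\theta)$, let $\E_\eta$ be the set of entire solutions such that
\[
\min\{u(x,t):|x|\leq1/\eta,\ |t|\leq1/\eta\}\leq\theta-\eta.
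\]
By Lemma~\ref{lem:compact}, $\E_\eta$ is compact. It contains $0$, and each $u\in\E$ has a neighborhood contained in some $\E_\eta$. From now on, constants may depend on $\eta$, but not on the solutions in $\E_\eta$. We write $\negl$ for a quantity which is bounded by $C_Kt^{-K}$ for every $K$ and all large $t$.

\begin{lem}\label{lem:growth}
For $u\in\E_\eta$ and large $r$, one has $\inf_{B_1(-r\m)}u(\cdot,-r)\leq Ce^{-cr}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:tilt} with $\xi=\m$, there exists $T$ such that $e^{\beta T/2}p_T*\1_{B_1}\geq2$ on $B_2(T\m)$. Choose $\eps_0\in(0,\theta)$ with $l\eps_0e^{\beta T}\leq\beta/2$. For $\eps\leq\eps_0$ and $s\leq T$, \eqref{eq:QP} gives $GQ_s(\eps\1_{B_1})\leq\beta/2$. Hence $Q_T(\eps\1_{B_1})\geq2\eps\1_{B_2(T\m)}$. By comparison, translation invariance and induction,
\begin{equation}\label{eq:double}
Q_{kT}(2^{-k}\eps_0\1_{B_1(x)})\geq\eps_0\1_{B_{k+1}(x+kT\m)},\qquad k\in\N.
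\end{equation}

The spatially constant solution $Q_t\eps_0$ increases to $\theta$. Fix $T'$ with $Q_{T'}\eps_0>\theta-\eta/2$. Let $k$ be the largest integer such that $r':=r-kT\geq T'+1/\eta$, and note that $r'\leq C$. Suppose that $u(\cdot,-r)\geq2^{-k}\eps_0$ on $B_1(-r\m)$. By \eqref{eq:double}, $u(\cdot,-r')\geq\eps_0$ on $B:=B_{k+1}(-r'\m)$. Then, by \eqref{eq:QP},
\[
u(x,t)\geq Q_{t+r'}\eps_0-\eps_0\,(P_{t+r'}\1_{\X\setminus B})(x)>\theta-\eta,\qquad|x|,|t|\leq1/\eta,
\]
provided that $k$ is large. This contradicts $u\in\E_\eta$.
\end{proof}

Next, we show that a small bump can travel with any velocity from $\Ups$ with only a polynomial loss.

\begin{lem}\label{lem:ballot}
There exist $K_1,K_2>0$ such that, for all large $N\in\N$ and all $\xi\in\Ups$, the function $\phi:=N^{-K_1}e^{-N\gamma(\xi)}\1_{B_1}$ satisfies $Q_N\phi\geq N^{-K_2}$ on $B_1(N\xi)$.
\end{lem}

\begin{proof}
Write $\la=\la_\xi$. By \eqref{eq:QP}, $Q_s\phi\leq CN^{-K_1}e^{-N\gamma(\xi)}e_\xi(\cdot,s)$. By \eqref{A5}, $b*e_\xi\leq Ce_\xi$. Since $\gamma(\xi)\geq0$, it follows that
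\[
(GQ_s\phi)(x)\leq CN^{-K_1}e^{-\la\cdot(x-s\xi)},\qquad0\leq s\leq N.
\]
Let $S_t$ be the L\'evy process which has the laws $p_t$ under $\mathbb{P}$ and $p_t^\xi$ under $\mathbb{P}^\xi$. For $x\in B_1(N\xi)$, the Feynman--Kac formula and the change of measure give
\begin{align*}
Q_N\phi(x)&=e^{\beta N}\,\mathbb{E}\Bigl[\phi(x-S_N)\exp\Bigl(-\int_0^N(GQ_{N-s}\phi)(x-S_s)\,ds\Bigr)\Bigr]\\
&\geq cN^{-K_1}\,\mathbb{E}^\xi\Bigl[\1_{\{|S_N-x|<1\}}\exp\Bigl(-CN^{-K_1}\int_0^Ne^{\la\cdot(S_s-s\xi)}ds\Bigr)\Bigr].
\end{align*}

Let $\Omega$ be the event that $|S_N-x|<1$ and $\la\cdot(S_k-\frac kNS_N)\leq0$ for all integers $0\leq k\leq N$. We use the classical cyclic argument. Cyclic permutations of the $N$ unit-time increments preserve their law and their sum. The permutation which starts at a maximum point of $\la\cdot(S_k-\frac kNS_N)$ makes all these quantities nonpositive. Therefore, by Lemma~\ref{lem:tilt},
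\[
\mathbb{P}^\xi(\Omega)\geq N^{-1}\,\mathbb{P}^\xi(|S_N-x|<1)\geq cN^{-1-d/2}.
\]
By \eqref{A3}, $\sup_{s\leq1}|S_s|$ has an exponential moment under $\mathbb{P}^\xi$, uniformly in $\xi\in\Ups$. Hence there exists $K_3$ such that, outside an event of probability $N^{-2-d}$, the oscillation of $S$ on each $[k,k+1]\subset[0,N]$ is at most $K_3\log N$. On the remaining part of $\Omega$, the integral in the last exponent is at most $CN^{1+CK_3}$. Taking $K_1>1+CK_3$, we get $Q_N\phi(x)\geq cN^{-K_1-1-d/2}$.
\end{proof}

\begin{prop}\label{prop:apriori}
There exists $K$ such that, for $u\in\E_\eta$ and large $t$,
\begin{gather}
\int u(-y,-t)H(y,t)\,dy\leq t^K,\label{eq:poly}\\
\sup\bigl\{(b*u)(-y,-t):D(y,t)\geq\log^2t\bigr\}=\negl.\label{eq:deep}
\end{gather}
\end{prop}

\begin{proof}
We claim that, for some $K_0$ and all large $t$,
\begin{equation}\label{eq:local}
\int_{B_1(-y)}u(x,-t)\,dx\leq t^{K_0}e^{-D(y,t)},\qquad y\in t\Ups.
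\end{equation}
Suppose that this fails at $(y,t)$. Since $u\leq\theta$, we have $D(y,t)\geq(K_0-1)\log t$. By \eqref{A2}, $p_1\geq c\,dy$ on $B_2$. Hence, by \eqref{eq:QP},
\[
u(\cdot,-t+1)\geq ct^{K_0}e^{-D(y,t)}\quad\text{on }B_1(-y).
\]
Choose $r\in[K_4\log t,K_4\log t+1)$ such that $N:=t-1-r$ is an integer. Here $K_4$ is so large that the bound in Lemma~\ref{lem:growth} is smaller than $t^{-K_2}$. Set $\xi:=(y-r\m)/N$. As $D$ is Lipschitz, $|N\gamma(\xi)-D(y,t)|\leq Cr$. Thus, if $K_0$ is large compared with $K_4$, then $\xi\in\Ups$ and
\[
u(\cdot,-t+1)\geq N^{-K_1}e^{-N\gamma(\xi)}\quad\text{on }B_1(-y).
\]
Lemma~\ref{lem:ballot} now gives $u(\cdot,-r)\geq N^{-K_2}$ on $B_1(-r\m)$, which contradicts Lemma~\ref{lem:growth}. This proves \eqref{eq:local}.

To get \eqref{eq:poly}, cover $t\Ups$ by $Ct^d$ unit balls centered in $t\Ups$ and apply \eqref{eq:local}. Outside $t\Ups$, use $u\leq\theta$ and \eqref{eq:dual}.

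Let now $D(y,t)\geq\frac12\log^2t$ and $r:=\log^{3/2}t$. The measure $e^{\beta r}p_r$ consists of an atom of mass $e^{-mr}$ (absent in the classical case) and a density bounded by $Ce^{\beta r}$. By Chernoff's bound, its mass outside some ball $B_{Cr}$ is at most $Ce^{-r}$. From $u(\cdot,-t)\leq P_ru(\cdot,-t-r)$ and \eqref{eq:local}, we get
\[
u(-y,-t)\leq\theta e^{-mr}+Ce^{-r}+t^{C}e^{Cr-\frac12\log^2t}=\negl.
\]
This implies \eqref{eq:deep}, because $D$ is Lipschitz and $b$ has an exponential moment.
\end{proof}

\section{The classification: proofs of Theorems~\ref{thm:main}, \ref{thm:cons}}\label{sec:proofs}

We begin with weighted estimates for the difference of two entire solutions (Lemma~\ref{lem:weighted}). Taking one of the solutions to be zero, we construct $\mu_u$ in Proposition~\ref{prop:limit}. In Proposition~\ref{prop:unique}, we show that $\mu_u$ determines $u$. In Proposition~\ref{prop:finite}, we realize the measures from $\M_0$. The general case then follows by compactness.

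Let $u_1,u_2\in\E_\eta$, and let $w$ and $n$ be as in Lemma~\ref{lem:kato}. We denote by $W(y,t)$, $\mathcal{N}(y,t)$ and $F(y,t)$ the values of $w$, $n$ and $u_1Gu_1-u_2Gu_2$ at the point $(-y,-t)$. Thus $|F|\leq\mathcal{N}$. Set
\[
A(t):=\int|W(y,t)|\,H(y,t)\,dy,\qquad\Gamma_t:=\{y:|D(y,t)|\leq\log^2t\}.
\]
By Duhamel's formula and \eqref{eq:QP}, for $s\geq t$,
\begin{equation}\label{eq:duh}
W(t)=\check P_tW(2t)-\int_t^{2t}\check P_{\sigma-t}F(\sigma)\,d\sigma,\qquad|W(t)|\leq\check P_{s-t}|W(s)|.
\end{equation}
In particular, by \eqref{eq:kdual} and Lemma~\ref{lem:k},
\begin{equation}\label{eq:Amon}
A(t)\leq(s/t)^{d/2}A(s),\qquad0<t\leq s.
\end{equation}
By \eqref{eq:dual}, \eqref{eq:nbound} and Proposition~\ref{prop:apriori},
\begin{equation}\label{eq:layer}
\int_{\{D<-\log^2t\}}H\,dy=\negl,\qquad\int_{\X\setminus\Gamma_t}\mathcal{N}H\,dy=\negl.
\end{equation}
Thus the nonlinearity is negligible outside the layer $\Gamma_t$.

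\begin{lem}\label{lem:weighted}
The following estimates hold for large $t$.
\begin{enumerate}
\item $\displaystyle\int_t^{2t}\!\!\int\mathcal{N}H\,dy\,ds\leq CA(2t)+\negl$.
\item If $\log^2t\leq\ell\leq\sqrt t$, then
\begin{equation}\label{eq:strip}
\int_{\{D\leq\ell\}}|W|H\,dy\leq C\ell t^{-1/2}A(2t)+\negl.
\end{equation}
\item Let $\Phi$ be smooth on $\Ups\times[\frac1{2t},\frac1t]$ and vanish for $\xi\in\partial\Ups$. With the norms taken on $\Ups$, set
\begin{gather*}
M_\Phi(s):=\int_{s\Ups}\Phi(y/s,1/s)\,W(y,s)H(y,s)\,dy,\\
\Theta:=t^{-1}\bigl(\|\Phi\|_1+\|\partial_\tau\Phi+\A\Phi\|_0\bigr)+t^{-2}\bigl(\|\Phi\|_3+\|\partial_\tau\Phi\|_1\bigr).
\end{gather*}
Then, for $t\leq s\leq2t$,
\begin{equation}\label{eq:cons}
|M_\Phi(s)-M_\Phi(t)|\leq C\,\Theta\,\bigl(A(2t)\log^2t+\negl\bigr).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
1. We test \eqref{eq:kato} with $H$ and apply Lemma~\ref{lem:wkb} with $\Phi\equiv1$. This gives
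\[
A'(s)\geq\int\mathcal{N}H\,dy-Cs^{-2}A(s)-Ce^{-s/2}.
\]
It remains to integrate over $[t,2t]$ and to use \eqref{eq:Amon}.

2. By \eqref{eq:duh}, \eqref{eq:kdual} and \eqref{eq:layer}, it suffices to show that $k_{z,2t}(S)\leq C\ell t^{-1/2}$ for $z\in2tV$, where $S:=\{y:|D(y,t)|\leq\ell\}$. On $S$, we have $|\nabla D|\geq c$. Hence $S$ is covered by the sets $S_i:=S\cap\{|\partial_iD|\geq c/d\}$, $1\leq i\leq d$. Since $D$ is concave, $S_i$ meets each line parallel to the $i$-th axis in a set of length at most $C\ell$. Therefore, $\int_{S_i}f\,dy\leq C\ell\|\partial_if\|_{L^1}$ for every density $f$, and Lemma~\ref{lem:k} applies.

3. We extend $\Phi$ to $\xi\in\X$ by a linear extension operator which is bounded in $C^k$ for each $k$. Let $\omega$ and $\mathcal{R}$ be as in Lemma~\ref{lem:wkb}. The equation for $w$ yields
\begin{equation}\label{eq:identity}
\frac{d}{d\sigma}\int W\omega\,dy=\int F\omega\,dy+\int W\mathcal{R}\,dy.
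\end{equation}
For $t\leq\sigma\leq2t$ and $y\in\Gamma_\sigma$, the point $y/\sigma$ lies within the distance $Ct^{-1}\log^2t$ from $\partial\Ups$. As $\Phi$ vanishes on $\partial\Ups$,
\begin{equation}\label{eq:small}
|\omega|\leq C\,\Theta H\log^2t\quad\text{on }\Gamma_\sigma.
\end{equation}
For the same reason, \eqref{eq:Rin} gives
\[
|\mathcal{R}|\leq Ct^{-1}\,\Theta H\log^2t\quad\text{on }\sigma\Ups\cup\Gamma_\sigma.
\]
By \eqref{eq:Rout} and \eqref{eq:layer}, the other parts of the two integrals on the right of \eqref{eq:identity} are $\Theta\,\negl$. We integrate \eqref{eq:identity} over $[t,s]$ and use the first statement and \eqref{eq:Amon}. This bounds the increment of $\int W\omega\,dy$ by the right-hand side of \eqref{eq:cons}. Finally, $\int W\omega\,dy-M_\Phi(\sigma)$ is an integral over $\{D<0\}$. It obeys the same bound, by \eqref{eq:small} and \eqref{eq:layer}.
\end{proof}

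\begin{prop}\label{prop:limit}
For $u\in\E_\eta$ and large $t$,
\begin{equation}\label{eq:34}
\int u(-y,-t)H(y,t)\,dy\leq Ct^{3/4}.
\end{equation}
The measures $\mu_u^t$ converge weakly to a finite measure $\mu_u$, and the mapping $u\mapsto\mu_u$ is continuous on $\E$.
\end{prop}

\begin{proof}
Take $u_1=u$ and $u_2=0$. For $\varphi\in C^\infty(\Ups)$, we have $\mu_u^t(\varphi)=M_{\gamma\varphi}(t)$. Hence, by \eqref{eq:cons},
\begin{equation}\label{eq:incr}
|\mu_u^s(\varphi)-\mu_u^t(\varphi)|\leq C\|\varphi\|_3\bigl(t^{-1}A(2t)\log^2t+\negl\bigr),\qquad t\leq s\leq2t.
\end{equation}
On the set $\{D\geq t^{1/4}\}$, we have $\gamma(y/t)\geq t^{-3/4}$. So \eqref{eq:strip} with $\ell=t^{1/4}$ gives
\begin{equation}\label{eq:Arec}
A(t)\leq t^{3/4}\mu_u^t(\Ups)+Ct^{-1/4}A(2t)+\negl.
\end{equation}

Suppose that $A(t)\leq Ct^p$ for some $p\geq3/4$. Summing \eqref{eq:incr} with $\varphi=1$ over dyadic intervals, starting from a fixed time, we get $\mu_u^t(\Ups)\leq C(1+t^{p-0.95})$. Then \eqref{eq:Arec} yields $A(t)\leq C(t^{3/4}+t^{p-1/5})$. Starting from \eqref{eq:poly}, we reach \eqref{eq:34} in finitely many steps.

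Now \eqref{eq:incr} implies that
\[
|\mu_u^s(\varphi)-\mu_u^t(\varphi)|\leq C\|\varphi\|_3\,t^{-1/5}\qquad\text{for all }s\geq t,
\]
uniformly in $u\in\E_\eta$. In particular, the masses are bounded, and $\mu_u^t$ converges weakly. Since $u\mapsto\mu_u^t(\varphi)$ is continuous for each $t$, the limit is continuous on each $\E_\eta$, and hence on $\E$.
\end{proof}

\begin{prop}\label{prop:unique}
If $u_1,u_2\in\E$ and $\mu_{u_1}=\mu_{u_2}$, then $u_1=u_2$.
\end{prop}

\begin{proof}
Choose $\eta$ with $u_1,u_2\in\E_\eta$. By \eqref{eq:34}, $A(t)=O(t^{3/4})$. We will show that, for each real $p\leq3/4$,
\begin{equation}\label{eq:boot}
A(t)=O(t^p)\quad\text{implies}\quad A(t)=O(t^{p-0.02}).
\end{equation}
Then $A(t)=\negl$, and \eqref{eq:Amon} forces $A\equiv0$. So $u_1=u_2$ for negative times, and hence for all times.

To prove \eqref{eq:boot}, fix a large $t$ and set
\[
\ell_1:=t^{0.48},\qquad\ell_2:=t^{0.4},\qquad r:=t^{0.88}.
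\]
Let $\psi(y):=\1_{\{D(y,t)\geq\ell_1\}}\operatorname{sign}W(y,t)$. Let $\bar\psi$ be the convolution of $\psi$ with a standard mollifier of radius $\ell_2$. Both functions are bounded by $1$ and supported in $\{D\geq\ell_1/2\}$. We have
\[
A(t)=\int_{\{D<\ell_1\}}|W|H\,dy+\int(\psi-\bar\psi)WH\,dy+\int\bar\psi\,WH\,dy=:J_1+J_2+J_3.
\]
By \eqref{eq:strip}, $J_1\leq Ct^{p-0.02}$.

\emph{Estimate of $J_2$.} By \eqref{eq:duh} and \eqref{eq:kdual},
\[
J_2=\int(WH)(z,2t)\,k_{z,2t}(\psi-\bar\psi)\,dz-\int_t^{2t}\!\!\int(FH)(z,s)\,k_{z,s}(\psi-\bar\psi)\,dz\,ds.
\]
By \eqref{eq:layer}, up to an error $\negl$, we may restrict the first integral to $z\in2tV$ and the second one to $z\in\Gamma_s$. If $s-t\geq r$, then the last statement of Lemma~\ref{lem:k} gives
\[
|k_{z,s}(\psi-\bar\psi)|\leq C\ell_2r^{-1/2}=Ct^{-0.04}.
\]
If $s-t<r$ and $z\in\Gamma_s$, then $D(tz/s,t)\leq\log^2s$. Hence the support of $\psi-\bar\psi$ is at a distance at least $c\ell_1$ from $tz/s$, and \eqref{eq:kconc} gives
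\[
|k_{z,s}(\psi-\bar\psi)|\leq Cr^{1/2}\ell_1^{-1}=Ct^{-0.04}.
\]
By the first statement of Lemma~\ref{lem:weighted}, $|J_2|\leq Ct^{p-0.04}$.

\emph{Estimate of $J_3$.} Let $\Phi$ solve the backward Dirichlet problem
\[
\partial_\tau\Phi+\A\Phi=0\ \text{ in }\Ups\times[0,1/t],\qquad\Phi=0\ \text{ on }\partial\Ups,\qquad\Phi(\xi,1/t)=\bar\psi(t\xi).
\]
The terminal condition is smooth and vanishes near $\partial\Ups$, so that $\Phi$ is smooth up to the boundary. By the maximum principle, $|\Phi|\leq C$. Set $\delta:=\ell_2/t=t^{-0.6}$, and pass to the variables $\xi/\delta$, $\tau/\delta^2$. In these variables, the boundary, the coefficients and the terminal condition are smooth uniformly in $t$, and the operator is uniformly elliptic. The local Schauder estimates up to the boundary \cite[Chapter~IV]{LSU} therefore give
\[
\|\Phi\|_1\leq C\delta^{-1},\qquad\|\Phi\|_3+\|\partial_\tau\Phi\|_1\leq C\delta^{-3}.
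\]

We have $J_3=M_\Phi(t)$. The function $\Phi/\gamma$ extends continuously to $\Ups\times[0,1/t]$. Hence, by the assumption,
\[
M_\Phi(s)=\int_\Ups\frac{\Phi(\xi,1/s)}{\gamma(\xi)}\,(\mu_{u_1}^s-\mu_{u_2}^s)(d\xi)\to0,\qquad s\to\infty.
\]
We apply \eqref{eq:cons} on the intervals $[s,2s]$ with $s=2^jt$, $j\geq0$. There,
\[
\Theta\leq C(s^{-1}\delta^{-1}+s^{-2}\delta^{-3})\leq C2^{-j}t^{-0.2}.
\]
Since $p\leq3/4$, it follows that
\[
|J_3|\leq Ct^{-0.2}\sum_{j\geq0}2^{-j}(2^jt)^p\log^2(2^jt)\leq Ct^{p-0.2}\log^2t.
\]
The three estimates together prove \eqref{eq:boot}.
\end{proof}

The next construction is the standard one for speeds above the minimal speed, cf.\ \cite{HN01,Zla}.

\begin{prop}\label{prop:finite}
For each $\mu\in\M_0$, there exists $u\in\E$ with $\mu_u=\mu$. It is non-decreasing in $\mu$, satisfies \eqref{eq:shift}, and $u(-s\m,-s)\to0$ as $s\to\infty$.
\end{prop}

\begin{proof}
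Let $\mu=\sum_ic_i\delta_{\xi_i}$. Write $e_i:=e_{\xi_i}$, $\la_i:=\la_{\xi_i}$, and set
\[
h:=\sum_i\frac{c_i\,e_i}{\gamma(\xi_i)\,(2\pi)^{d/2}\sqrt{\det\La''(\la_i)}}.
\]
By \eqref{eq:dual} and Laplace's method, the measures \eqref{eq:mut} with $h$ in place of $u$ converge to $\mu$.

Let $u^s(\cdot,t):=Q_{t+s}\min\{\theta,h(\cdot,-s)\}$ for $t\geq-s$. By \eqref{eq:QP}, $u^s\leq\min\{\theta,h\}$. Hence $u^s$ is non-increasing in $s$. By Lemma~\ref{lem:compact}, it converges to an entire solution $u\leq h$ as $s\to\infty$. Since $h(-s\m,-s)\leq Ce^{-\beta s}$, we have $u\in\E$. The monotonicity in $\mu$ and \eqref{eq:shift} are clear from the construction.

Choose $\eps\in(0,1)$ so small that, for all $i$,
\[
\kappa_i:=(1+\eps)\La(\la_i)-\La((1+\eps)\la_i)=\eps\gamma(\xi_i)+O(\eps^2)>0.
\]
We have $Gu^s\leq\min\{\beta,Ch\}$. Therefore, both $u^sGu^s$ and $(h-\theta)_+$ are at most $C\sum_ie_i^{1+\eps}$. Moreover,
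\[
P_r\,e_i^{1+\eps}(\cdot,\sigma)=e^{-\kappa_ir}e_i^{1+\eps}(\cdot,\sigma+r).
\]
Duhamel's formula for $h-u^s$ now gives, in the limit,
\begin{equation}\label{eq:sandwich}
h-C\sum_ie_i^{1+\eps}\leq u\leq h.
\end{equation}
Taking $\la=(1+\eps)\la_i$ in \eqref{eq:gamma}, we see that $e^{t\gamma(\xi)}e_i^{1+\eps}(-t\xi,-t)\leq e^{-\kappa_it}$. Hence $\mu_u=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:limit} and~\ref{prop:unique}, the mapping $u\mapsto\mu_u$ is well defined, continuous and injective. By Proposition~\ref{prop:finite}, its range contains $\M_0$.

The set $\{u\in\E:u(0,0)=\theta/2\}$ is compact, and $\mu_u\neq0$ on it by the injectivity. Hence $\mu_u(\Ups)\geq c_0$ on this set, for some $c_0>0$. Given $M>0$, choose $s_0>0$ with $Me^{-\beta s_0}<c_0$. Let $\mu\in\M_0$ and $\mu(\Ups)\leq M$. By \eqref{eq:shift}, for $s\geq s_0$, the measure of $u_\mu(\cdot-s\m,\cdot-s)$ has a mass smaller than $c_0$. Thus the continuous function $s\mapsto u_\mu(-s\m,-s)$ omits the value $\theta/2$ on $[s_0,\infty)$. As it tends to $0$, we conclude that $u_\mu(-s_0\m,-s_0)<\theta/2$. So all these $u_\mu$ belong to one compact set $\E_\eta$, where $\eta=\eta(M)$.

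Any $\mu\in\M$ with $\mu(\Ups)\leq M$ is a weak limit of measures $\mu_j\in\M_0$ of the same mass. A limit point $u\in\E_{\eta(M)}$ of the sequence $u_{\mu_j}$ satisfies $\mu_u=\mu$, by the continuity. Hence the mapping is onto, and the preimage of $\{\mu:\mu(\Ups)\leq M\}$ lies in a compact set. It follows that the inverse mapping is continuous. The mass $\mu_u(\Ups)$ is bounded on each $\E_\eta$. Therefore, $u_\mu$ leaves every $\E_\eta$ as $\mu(\Ups)\to\infty$, i.e.\ $u_\mu\to\theta$.

The identity \eqref{eq:shift} extends from $\M_0$ to $\M$ by continuity. If $u_\mu\leq u_\nu$, then $\mu\leq\nu$ by \eqref{eq:mut}. For the converse, approximate $\mu$ and $\nu-\mu$ by measures from $\M_0$ and use Proposition~\ref{prop:finite}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
1. If the statement failed, Lemma~\ref{lem:compact} would give an entire solution outside the closure of $\{u_\mu:\mu\in\M_0\}$. By Theorem~\ref{thm:main}, this closure is $\E\cup\{\theta\}$.

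2. By \eqref{eq:shift}, $u_\mu(x,t)=u_{e_\xi(x,t)\mu}(0,0)$. The right-hand side is a non-decreasing function of the number $e_\xi(x,t)$, with the limits $0$ and $\theta$.

3. By \eqref{eq:shift} and the injectivity, $u_\mu$ is invariant under the shifts by $(cs,s)$, $s\in\R$, if and only if $\La_\xi=\la_\xi\cdot c$ for $\mu$-almost all $\xi$. By \eqref{eq:gamma}, $\La_\xi-\la_\xi\cdot c\geq\gamma(c)$, with equality only for $\xi=c$. Hence $\mu=0$ if $\gamma(c)>0$, and $\mu$ is a multiple of $\delta_c$ if $\gamma(c)=0$. In the latter case $\la_c\neq0$, so that, by \eqref{eq:shift}, the positive multiples of $\delta_c$ correspond to the spatial translates of a single planar wave.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:tilt}]
In the classical case, $p_t^\xi$ is a Gaussian measure, and the statement is immediate. In the nonlocal case, $p_t^\xi$ is the compound Poisson law with the jump intensity $\ka a(y)e^{\la_\xi\cdot y}$. Its mean is $t\nabla\La(\la_\xi)=t\xi$, and its covariance is $t\La''(\la_\xi)$.

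By \eqref{A2}, the jump intensity is at least $c_1j$ for all $\xi\in V$. Here $c_1>0$, and $j$ is a fixed even probability density which is the square of a smooth function with compact support. Hence $p_t^\xi=q_t*r_t^\xi$, where
\[
q_t=e^{-c_1t}\delta_0+\tilde q_t,\qquad\tilde q_t:=e^{-c_1t}\sum_{k\geq1}\frac{(c_1t)^k}{k!}\,j^{*k},
\]
and $r_t^\xi$ is a probability measure with the mean $t\xi$ and a variance at most $Ct$. We take $f:=\tilde q_t*r_t^\xi$.

The Fisher information of $j$ is finite. By Stam's inequality \cite{Sta}, that of $j^{*k}$ is at most $C/k$. Therefore, $\|\nabla j^{*k}\|_{L^1}\leq Ck^{-1/2}$, and $\|\nabla f\|_{L^1}\leq Ct^{-1/2}$.

By Chebyshev's inequality, $r_t^\xi(B_{R\sqrt t}(t\xi))\geq1/2$ for some fixed $R$. By the local limit theorem for $j^{*k}$, we have $\tilde q_t\geq ct^{-d/2}$ on $B_{(R+1)\sqrt t}$ for large $t$. These two bounds give the lower estimate for $f$.
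\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:wkb}]
In the classical case, a direct computation gives $\mathcal{R}=-t^{-2}H\,(\partial_\tau\Phi+\Delta\Phi)$, so that $\A=\Delta$.

Consider the nonlocal case, and write $\xi=y/t$, $\la=\la_\xi$. By \eqref{eq:dual},
\begin{equation}\label{eq:dt}
\partial_t\omega=H\Bigl(\La_\xi\Phi-\frac1t\Bigl(\xi\cdot\nabla\Phi+\frac d2\,\Phi\Bigr)-\frac1{t^2}\,\partial_\tau\Phi\Bigr).
\end{equation}
Next, $\omega(y-\zeta,t)=H(y,t)\,e^{\la\cdot\zeta}f_\zeta(1/t)$, where
\[
f_\zeta(\eps):=\Phi(\xi-\eps\zeta,1/t)\,e^{R(\eps)},\qquad R(\eps):=\eps\int_0^1(1-\sigma)\,\gamma''(\xi-\sigma\eps\zeta)\zeta\cdot\zeta\,d\sigma\leq0.
\]
Let $\xi\in V$. If $\eps|\zeta|\leq1$, then $|R^{(k)}(\eps)|\leq C|\zeta|^{k+1}$ for $k=1,2,3$. Taylor's formula gives
\begin{align*}
f_\zeta(\eps)=\Phi&+\eps\Bigl(-\zeta\cdot\nabla\Phi+\frac12(\gamma''(\xi)\zeta\cdot\zeta)\,\Phi\Bigr)+\frac{\eps^2}2f_\zeta''(0)\\
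&+O\bigl(\eps^3\|\Phi\|_3(1+|\zeta|)^7\bigr).
\end{align*}
For $\eps|\zeta|>1$ and $\eps\leq1$, this expansion holds as well, since each of its terms is then dominated by the remainder. Here $f_\zeta''(0)$ is the sum of $\nabla^2\Phi\,\zeta\cdot\zeta$ and of lower-order terms in $\Phi$, whose coefficients are smooth in $\xi$ and polynomial in $\zeta$. We define
\[
\A\Phi:=\frac\ka2\int f_\zeta''(0)\,a(\zeta)e^{\la\cdot\zeta}d\zeta.
\]
The measure $\ka a(\zeta)e^{\la\cdot\zeta}d\zeta$ has the mass $\La_\xi+m$, the first moment $\xi$, and the second moment $\La''(\la)$. All its moments are bounded for $\xi\in V$. Since $\operatorname{tr}(\La''(\la)\gamma''(\xi))=-d$, we obtain
\[
\ka a*\omega-m\omega=H\Bigl(\La_\xi\Phi-\frac1t\Bigl(\xi\cdot\nabla\Phi+\frac d2\,\Phi\Bigr)+\frac1{t^2}\,\A\Phi+O(t^{-3}\|\Phi\|_3)\Bigr).
\]
Together with \eqref{eq:dt}, this proves \eqref{eq:Rin}.

For an arbitrary $\xi$, the inequality $R\leq0$ gives $\ka|a*\omega|\leq\|\Phi\|_0(\La_\xi+m)H$. By \eqref{eq:dual}, $|\La_\xi|\leq C(1+|\xi|^2)$. Hence, in both cases,
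\[
|\mathcal{R}|\leq C(1+|\xi|^2)\bigl(\|\Phi\|_2+\|\partial_\tau\Phi\|_0\bigr)H.
\]
Outside $V$, we have $e^{t\gamma}\leq e^{1-t}e^{\gamma}$, and \eqref{eq:Rout} follows.
\end{proof}

\end{document}
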